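\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\title{Random symmetric matrices: unconditional irreducibility of the characteristic polynomial}
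\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for large $n$, the characteristic polynomial of a uniformly random $n\times n$ symmetric $\{\pm1\}$-matrix is irreducible with probability at least $1-2\exp(-\sqrt n/(\log n)^3)$. This answers a question of Eberhard unconditionally. Ferber, Jain, Sah, and Sawhney had obtained irreducibility under the extended Riemann hypothesis, with failure probability $\exp(-\Omega(n^{1/4}))$. Our proof works at the prime $2$ and uses no information about the distribution of primes. Its main step shows that a matrix with many reducible neighbors, under a suitable switching operation, can be described using $o(n^2)$ bits.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A random integer polynomial of large degree is expected to be irreducible unless there is a visible reason for it to factor. For polynomials with independent $\{0,1\}$-coefficients, this is the conjecture of Odlyzko and Poonen \cite{OP93}. Breuillard and Varj\'u \cite{BV19} proved it under the Riemann hypothesis for Dedekind zeta functions (ERH), and Kogler \cite{Kog26} recently proved it unconditionally. Unconditional results for other coefficient distributions were obtained earlier in \cite{BK20,BKK23}.

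Less is known about characteristic polynomials. For matrices with independent entries, Eberhard \cite{Ebe22} proved irreducibility under ERH, and unconditionally when the entries are uniform modulo a product of four primes. He asked about the symmetric matrix $M_n$ whose entries on and above the diagonal are independent uniform signs. Ferber, Jain, Sah, and Sawhney \cite{FJSS23} showed under ERH that its characteristic polynomial is irreducible with probability at least $1-2\exp(-cn^{1/4})$. The best unconditional result we know of is due to Xiang \cite[Remark~14.5]{Xia26}: for fixed $\eta<1/12$, with probability $1-o(1)$ there is no factor of degree at most $n^{\eta}$. We remove ERH from the theorem of \cite{FJSS23} and also improve its probability bound.

\begin{theorem}\label{thm:main}
For all sufficiently large $n$, the polynomial $\varphi(x)=\det(x\,\Id-M_n)$ is irreducible over $\Q$ with probability at least $1-2\exp(-\sqrt n/(\log n)^3)$.
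\end{theorem}

\begin{remark}
The first two rows of $M_n$ agree with probability $2^{-n}$, so the failure probability is at least $2^{-n}$. We expect it to be exponentially small, but we do not prove this.
\end{remark}

The conditional proofs count the irreducible factors of $\varphi$ by averaging its number of roots modulo $p$ over primes $p$. They need ERH because the primes for which this number is understood are far smaller than the discriminant of $\varphi$. We avoid prime counting altogether. Factors of degree slightly below $\sqrt n$ or less are excluded by a union bound and known invertibility estimates. Our contribution is the following result on the remaining degrees, whose proof is self-contained.

\begin{theorem}\label{thm:large}
Fix $c_0>0$. If $n$ is sufficiently large and $n^{c_0}\le d\le\sqrt n/(\log n)^{0.6}$, then
\[\PP\big[\varphi\text{ has a factor in }\Z[x]\text{ of degree in }[d,n/2]\big]\le\exp\big(-d/(\log n)^{2.4}\big).\]
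\end{theorem}

The idea is as follows. A rational factor of $\varphi$ is, up to a correction of small degree, one of a few products of $2$-adic factors. Its top coefficients are small integers. Each of them is cheap to write down, yet it gives an equation for the matrix which holds to infinite $2$-adic precision. We introduce switchings which act on the underlying $\{0,1\}$-matrix by conjugation modulo $2$, and so perturb the $2$-adic factors only slightly. Unless reducibility is very rare, a typical reducible matrix has many reducible neighbors under these switchings and under flips within one row. The carries created by the switchings make the resulting equations independent (Proposition~\ref{prop:rank}). Consequently $o(n^2)$ bits determine the matrix, which can be true for only a negligible fraction of all matrices.

\begin{remark}
Several ingredients have precedents. Recognizing rational factors among $p$-adic ones by the size of their power sums is the basis of van Hoeij's factoring algorithm \cite{vH02}. Our switchings are a modulo $2$ analog of those of Godsil and McKay \cite{GM82}, and carries modulo $4$ also appear, in a different argument, in \cite{Kog26}. Recovering a symmetric integer matrix from the lattice spanned by its walk vectors is the approach of Wang and Xu \cite{WX06}; see also \cite{Xia26}. The treatment of all primes at once in Appendix~\ref{app:generate} follows an idea of Nguyen and Wood \cite{NW22}, and the union bound in Appendix~\ref{app:main} is that of O'Rourke and Wood \cite{OW19}.
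\end{remark}

\subsection{Organization}
Section~\ref{sec:structure} introduces the switchings and proves the structural results that we need modulo $2$. Section~\ref{sec:proof} contains the encoding argument which proves Theorem~\ref{thm:large}. We deduce Theorem~\ref{thm:main} in Appendix~\ref{app:main}. Appendix~\ref{app:generate} proves Proposition~\ref{prop:generate}, on generating $\Z^n$ from a few coordinate vectors.

\section{Structure Theorems Modulo Two}\label{sec:structure}

Throughout, $n$ is large, $L=\log n$, and $d$ is as in Theorem~\ref{thm:large}. Set
\[K=\lceil10dL^{-2.4}\rceil,\quad J=\lceil dL^{-2.35}\rceil,\quad r=\lceil dL^{-0.1}\rceil,\quad t=\lceil nL^{0.2}/d\rceil,\quad w=\lceil nL^{1.3}/d\rceil.\]
Then $L=o(K)$, $\sqrt n=o(t)$, $w=o(n)$, and
\begin{equation}\label{eq:param}
K=o(J),\quad J=o(r),\quad r=o(\min(d,t)),\quad n=o(rt),\quad tL=o(w),\quad wJL=o(n).
\end{equation}
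Fix disjoint sets $B_1,\dots,B_{2t},I,T\subseteq[n]$ with $|B_i|=4$, $|I|=t$, and $|T|=w$. Let $B=\bigcup_iB_i$. We write $\one$ for the all-ones vector and $e_a$ for the coordinate vectors. A bar denotes reduction modulo $2$; we omit it on vectors and matrices when working over $\F_2$. The \emph{Krylov space} of a vector under an operator is the smallest invariant subspace containing the vector.

Write $M_n=2A-\one\one^T$, so that $A$ is a uniformly random symmetric $\{0,1\}$-matrix. Define
\[\cL_A=\begin{bmatrix}y\,\Id-A&\one\\ \one^T&-2\end{bmatrix},\qquad f_A=\det\cL_A=-2^{1-n}\varphi(2y)\in\Z[y].\]
Let $\cO$ be the ring of fractions $a/b$ with $a,b\in\Z_2[y]$ and $\bar b\ne0$. If $\bar f_A\neq0$, then $\cL_A^{-1}$ has entries in $\cO$, and we let $G_A$ be its top-left $n\times n$ block. We drop the subscript $A$ when there is no ambiguity.

For a finite set $S$ of monic irreducible polynomials in $\F_2[y]$, let $\Res_S$ be the sum of the residues at those poles which are $2$-adically integral and reduce to a root of a member of $S$. Then $\Res_S$ maps $\cO$ to $\Z_2$ and reduces modulo $2$ to the corresponding sum of residues on $\F_2(y)$. Indeed, by Hensel's lemma $b=b_1b_2$, where $b_1$ is monic and contains exactly these roots of $b$. The element $b_2$ is a unit in $\Z_2[y]/(b_1)$, and $\Res_S(a/b)$ is the coefficient of $y^{\deg b_1-1}$ in the remainder of $ab_2^{-1}$ modulo $b_1$.

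We first describe $f$ and $G$ modulo $2$. Working over $\F_2$, let $\nu\ge1$ be least such that $\one^TA^{\nu-1}\one=1$, with $\nu=\infty$ if there is no such integer.

\begin{lemma}\label{lem:compress}
Suppose $\nu<\infty$. The dot product is nondegenerate on $V=\{\one,A\one,\dots,A^{\nu-1}\one\}^\perp\subseteq\F_2^n$, which has dimension $n-\nu$ and does not contain $\one$. Let $z\mapsto\wh z$ be the orthogonal projection onto $V$, and define the self-adjoint operator $\wh A$ on $V$ by $\wh Az=\wh{Az}$. Then $\bar f$ is the characteristic polynomial of $\wh A$, and for $z\in V$,
\[Az-\wh Az\in\langle\one\rangle,\qquad Gz=(y-\wh A)^{-1}z.\]
\end{lemma}
\begin{proof}
The Gram matrix of $\one,\dots,A^{\nu-1}\one$ has ones on the antidiagonal and zeros above it, which gives the first assertion. For $z\in V$, the vector $Az-\wh Az$ lies in $V^\perp$ and is orthogonal to $\one,\dots,A^{\nu-2}\one$, so it is a multiple of $\one$. Thus, in suitable constant bases, $\bar\cL$ is block triangular, with a diagonal block from $V\oplus\F_2$ to $V\oplus\langle\one\rangle$ of determinant $\det(y-\wh A)$. This determinant divides $\bar f=\det(y-A)\cdot\one^T(y-A)^{-1}\one$, and both have degree $n-\nu$. Finally, $x=(y-\wh A)^{-1}z$ satisfies $\one^Tx=0$, and $(y-A)x-z$ is a multiple of $\one$. Hence $x=Gz$.
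\end{proof}

Every orthogonal matrix $O$ over $\F_2$ fixes $\one$, since its rows have odd weight. Hence conjugation by $O$ preserves $\nu$ and $\bar f$ and conjugates $\wh A$ and $\bar G$. It also preserves the law of $A$. We exploit this symmetry through the following lemma.

\begin{lemma}\label{lem:basis}
Let $O$ be a uniformly random orthogonal matrix over $\F_2$ with columns $u_1,\dots,u_n$, and let $\Sigma,\Sigma'\subseteq[n]$ be disjoint. Condition on $(u_a)_{a\in\Sigma}$, and let $z_1,\dots,z_m$ be linearly independent modulo the span of these vectors and $\one$. Then the array $(z_i\cdot u_b)_{i\le m,\,b\in\Sigma'}$ takes any given value with probability at most $2^{2m^2-m|\Sigma'|}$.
\end{lemma}
\begin{proof}
By passing to the orthogonal complement of the conditioned vectors, we may assume $\Sigma=\emptyset$. Condition on $O^Tz_1,\dots,O^Tz_{i-1}$, and let $Y$ be the $i$-dimensional span of these vectors and $\one$. Then $O^Tz_i$ is uniform on the orbit of some $z\notin Y$ under the pointwise stabilizer of $Y$. This orbit lies in $z+Y^\perp$. For $v\in Y^\perp$, the map $x\mapsto x+(x\cdot v)v$ is orthogonal and fixes $Y$. So the orbit contains $z+v$ whenever $v\cdot z=1$, which accounts for half of $z+Y^\perp$. Therefore the coordinates of $O^Tz_i$ in $\Sigma'$ take any given value with probability at most $2^{1+i-|\Sigma'|}$. Now multiply over $i$.
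\end{proof}

\begin{definition}
For $\eps\in\F_2^n$, the pair $(A,\eps)$ is \emph{regular} if $\nu\le2K$, the operator $\wh A$ has at most $2^K$ invariant subspaces, and the Krylov space of $\wh\eps$ has codimension at most $K$ in $V$. The matrix $A$ is \emph{regular} if $(A,\eps)$ is regular for some $\eps$.
\end{definition}

If $A$ is regular, then $\bar f$ has at most $2^K$ monic divisors, and
\begin{equation}\label{eq:kernel}
\dim\ker p(\wh A)\le\deg p+K\qquad\text{for all nonzero }p\in\F_2[y].
\end{equation}

\begin{lemma}\label{lem:regular}
For fixed $\eps\notin\{0,\one\}$, the pair $(A,\eps)$ is regular with probability $1-O(n^22^{-K})$.
\end{lemma}
\begin{proof}
Reveal the vectors $z_j=A^j\one$ in order. While $z_0,\dots,z_j$ are independent, $Az_j$ is conditionally uniform among the $2^{n-j}$ vectors whose products with $z_0,\dots,z_{j-1}$ are those forced by symmetry. So $\one^TA^{2j+1}\one=z_j^TAz_j$ is a fresh uniform bit, and independence fails at the next step with probability at most $2^{2j+1-n}$. Hence $\PP[\nu>2K]\le2^{-K}+2^{2K-n}$.

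By Lemma~\ref{lem:compress}, every invariant subspace $Z$ of $\wh A$ satisfies
\begin{equation}\label{eq:invariant}
Z\subseteq\one^\perp,\qquad\one\notin Z,\qquad AZ\subseteq Z+\langle\one\rangle.
\end{equation}
Fix $Z$ satisfying the first two conditions, with $\dim Z=m$ and $\dim(Z\cap Z^\perp)=\rho$. The third condition says that the form $A$ vanishes on $Z\times(Z+\langle\one\rangle)^\perp$. These two subspaces meet in dimension $\rho$, so this has probability $2^{-m(n-1-m)+\binom\rho2}$. By counting ordered bases, there are at most $4\cdot2^{\rho(n-1)-\binom\rho2-\rho^2}$ choices for $Z_0=Z\cap Z^\perp$. There are then at most $4\cdot2^{(m-\rho)(n-1-m-\rho)}$ choices for $Z/Z_0$ inside $(Z_0+\langle\one\rangle)^\perp/Z_0$. The product of these three quantities is $16$. Thus the expected number of subspaces satisfying \eqref{eq:invariant} is $O(n^2)$, and Markov's inequality handles the second requirement.

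For the third, we may replace $\eps$ by $O\eps$ for a random orthogonal $O$. By the proof of Lemma~\ref{lem:basis}, $O\eps$ is uniform on a set of size at least $2^{n-2}$. So the expected number of $Z$ satisfying \eqref{eq:invariant} with $\dim Z>K$ and $Z\perp O\eps$ is $O(n^22^{-K})$. If the Krylov space of $\wh{O\eps}$ has codimension greater than $K$, its orthogonal complement in $V$ is such a $Z$.
\end{proof}

We now define the switchings. Let $v_i$ be the indicator vector of $B_i$. For $\eta\in\{0,1\}^{2t}$, let
\[\Gamma_\eta=\Id+\sum_i\eta_iv_iv_i^T,\]
and let $\sigma_\eta A$ be the $\{0,1\}$-matrix congruent to $\Gamma_\eta A\Gamma_\eta$ modulo $2$. Since $|B_i|=4$, the matrix $\Gamma_\eta$ is an orthogonal involution modulo $2$. The maps $\sigma_\eta$ form an action of $\F_2^{2t}$ which preserves $\bar f$ and regularity. Bordering $\Gamma_\eta$ by a diagonal entry $1$, we can write
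\begin{equation}\label{eq:switch}
\Gamma_\eta\cL_{\sigma_\eta A}\Gamma_\eta=\cL_A+2E_\eta,
\end{equation}
where $E_\eta$ is symmetric with entries in $\Z[y]$.

A \emph{rectangle} is a choice of $\alpha^0,\alpha^1,\beta^0,\beta^1\in\{0,1\}^t$. Its four \emph{corners} are the points $(\alpha^i,\beta^j)\in\{0,1\}^{2t}$, and its \emph{sides} are $\alpha=\alpha^0+\alpha^1$ and $\beta=\beta^0+\beta^1$ in $\F_2^t$. For an $n\times n$ matrix $X$, let $X[i,j]$ denote its $B_i\times B_{t+j}$ block.

\begin{lemma}\label{lem:carry}
The following statements hold modulo $2$.
\begin{enumerate}
\item For $a\in B_i$ we have $(E_\eta)_{aa}=\eta_i(y+b_a)$, where $b_a\in\F_2$ depends only on $A$. All other diagonal entries of $E_\eta$ vanish.
\item There is a fixed function $\Psi\colon\F_2^{4\times4}\to\F_2^{4\times4}$, not identically zero, with the following property. The sum $E$ of $E_\eta$ over the corners of a rectangle with sides $\alpha,\beta$ satisfies $E[i,j]=\alpha_i\beta_j\Psi(A[i,j])$, and it vanishes outside these blocks and their transposes.
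\end{enumerate}
\end{lemma}
\begin{proof}
An entry of $E_\eta$ depends only on those $\eta_i$ for which $B_i$ contains its row or column index, and it is zero when these $\eta_i$ vanish. Since $\Gamma_\eta^2=\Id+6\sum_i\eta_iv_iv_i^T$, we obtain (1). In (2), entries depending on only one half of $\eta$ cancel in pairs. So does the block $[i,j]$, unless $\alpha_i=\beta_j=1$. In that case we obtain the sum of $E_\eta[i,j]$ over the four values of $(\eta_i,\eta_{t+j})$, which is a function $\Psi$ of $A[i,j]$ alone.

To see that $\Psi\neq0$, take $A[i,j]=D=\operatorname{diag}(1,1,0,0)$ and let $z=(0,0,1,1)^T$. For $(\eta_i,\eta_{t+j})=(0,0),(1,0),(0,1),(1,1)$, the block $[i,j]$ of $\Gamma_\eta(\sigma_\eta A)\Gamma_\eta$ is congruent modulo $4$ to $D$, $-D$, $-D$, $D+2zz^T$, respectively. Hence $\Psi(D)=zz^T$.
\end{proof}

If $f=gh$ and $Q$ divides both $\bar g$ and $\bar h$, then $f$ lies in the ideal $(2,Q)^2$ of $\Z[y]$. Our first use of the switchings shows that this rarely happens with $Q$ of large degree.

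\begin{proposition}\label{prop:shared}
With probability at least $1-2^{1-K}$, either $A$ is not regular or there is no $Q\in\F_2[y]$ of degree at least $20K$ with $f_A\in(2,Q)^2$.
\end{proposition}
\begin{proof}
Fix a regular pair $(A_0,\eps)$. It suffices to prove the bound for $\sigma_\eta A$, where $A=O^TA_0O$ and $O,\eta$ are uniform and independent. Below, $G$, $V$, and $\wh A$ refer to $A_0$. Any relevant $Q$ divides $\bar f$, so there are at most $2^K$ candidates. Fix one.

As $G$ is symmetric, the map $\Lambda\colon\F_2^n\to\F_2[y]/(Q)$ given by $\Lambda(z)=\bar f\cdot z^TGz$ is linear. We claim that it has rank at least $9K$. By Kronecker's theorem on Hankel matrices, the reduced denominator of $\wh\eps^{\,T}G\wh\eps$ has degree equal to the rank of the dot product on the Krylov space of $\wh\eps$. This rank is at least $\dim V-2K$, so the greatest common divisor of $\Lambda(\wh\eps)$ and $Q$ has degree at most $2K$. Moreover, $\Lambda(p(\wh A)\wh\eps)=p^2\Lambda(\wh\eps)$, because $(p(\wh A)^2-p(y)^2)(y-\wh A)^{-1}$ has polynomial entries. This is nonzero whenever $p\ne0$ and $\deg p<9K$, which proves the claim.

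Take determinants in \eqref{eq:switch}, using $(\det\Gamma_\eta)^2\equiv1\pmod 8$ and Lemma~\ref{lem:carry}(1). Off-diagonal terms pair up, and we obtain
\[\frac{f_{\sigma_\eta A}-f_A}2\equiv\sum_{i=1}^{2t}\eta_i\psi_i\pmod{(2,Q)},\qquad\psi_i=\sum_{a\in B_i}(y+b_a)\Lambda(u_a).\]
Since $(2,Q)^2\cap2\Z[y]=(4,2Q)$, the sum $\sum_i\eta_i\psi_i$ is constant on the set of $\eta$ with $f_{\sigma_\eta A}\in(2,Q)^2$.

Choose linear functionals $\lambda_1,\dots,\lambda_{4K}$ on $\F_2[y]/(Q)$ such that the $8K$ vectors representing the maps $\lambda_l\circ\Lambda$ and $\lambda_l\circ y\Lambda$ are independent modulo $\one$. This can be done greedily: each of $\Lambda$, $y\Lambda$, $(y+1)\Lambda$ has rank at least $9K-1$, so each new functional must avoid three subspaces of codimension at least $2$. For fixed bits $(b_a)$, Lemma~\ref{lem:basis} shows that the $4K\times2t$ matrix $(\lambda_l(\psi_i))$ has rank at most $2K$ with probability at most $2^{128K^2}2^{2K(4K+2t)-8Kt}$. Summing over the $2^{8t}$ choices of $(b_a)$ and over $Q$ gives at most $2^{-K}$. Outside this event, each $Q$ occurs for at most a $2^{-2K}$ fraction of $\eta$, and a union bound over $Q$ completes the proof.
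\end{proof}

The next proposition is the key structural result. It will show that the equations coming from different switchings are independent. For a symmetric matrix $X$ over $\F_2$, define the $t\times t$ matrix
\[\Phi(A,X)_{ij}=\langle\Psi(A[i,j]),X[i,j]\rangle,\]
where the pairing is the sum of entrywise products. Given $\eps\in\F_2^n$, a set $S$, and $q\in\F_2[y]$, let
\begin{equation}\label{eq:X}
X(\omega)=\Res_S\big(q\,G(\omega\eps^T+\eps\omega^T)G\big)\qquad(\omega\in\F_2^n).
\end{equation}
Call $S$ \emph{balanced} if the part of $\bar f$ composed of members of $S$ and the complementary part both have degree at least $d/2$.

\begin{proposition}\label{prop:rank}
With probability at least $1-2^{-n}$, the matrix $A$ has the following property $(\dagger)$. Whenever $(A,\eps)$ is regular, $S$ is balanced, and $q\ne0$ has degree at most $2J$, all but $2^{O(r)}$ vectors $\omega\in\F_2^n$ satisfy
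\[\rank\Phi(A,X(\omega))>2^{-20}r.\]
\end{proposition}
\begin{proof}
Let $R=30r$. Call $X$ \emph{rich} if all seven nontrivial linear combinations of $\Id,A,X$ have rank at least $R$.

\textbf{Step 1: All but $2^{O(r)}$ of the matrices $X(\omega)$ are rich.}
This step is deterministic. Decompose $V=V_1\oplus V_2$ orthogonally into the $S$-primary part of $\wh A$ and its complement. Write $\omega_i,\eps_i$ for the components in $V_i$. By \eqref{eq:kernel}, the matrices $\Id,A,A+\Id$ have rank at least $R$, and the corresponding forms vanish on $V_1\times V_2$. So if $X(\omega)$ is not rich, its block $H\colon V_2\to V_1$ has rank less than $R$.

Let $G_i$ be the restriction of $(y-\wh A)^{-1}$ to $V_i$. Then $H=\Res_S(qG_1(\omega_1\eps_2^T+\eps_1\omega_2^T)G_2)$. All poles of $G_1$ belong to $S$ and none of those of $G_2$ do. Using $\wh AG_i=G_i\wh A=yG_i-\Id$, we find
\begin{equation}\label{eq:sylvester}
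\wh AH-H\wh A=a\eps_2^T+b\omega_2^T,\qquad a=q(\wh A)\omega_1,\quad b=q(\wh A)\eps_1.
\end{equation}
The Krylov spaces of $b$ and $\eps_2$ have dimension at least $d/2-K-2J>R$.

Let $Y_1$ and $Y_2$ be the ranges of $H$ and $H^T$. Let $s_1$ be the dimension of $\langle a,b\rangle$ modulo $Y_1$, and let $s_2$ be that of $\langle\eps_2,\omega_2\rangle$ modulo $Y_2$. By \eqref{eq:sylvester},
\[\wh AY_1\subseteq Y_1+\langle a,b\rangle,\qquad\wh AY_2\subseteq Y_2+\langle\eps_2,\omega_2\rangle.\]
If $s_1=0$, then $Y_1$ contains the Krylov space of $b$, which is impossible. Similarly $s_2\neq0$. The left side of \eqref{eq:sylvester} vanishes in $(V_1/Y_1)\otimes(V_2/Y_2)$, so $s_1+s_2\le2$. Hence $s_1=s_2=1$.

Write $Y_1+\langle a,b\rangle=Y_1+\langle z\rangle$. The $2R+2$ vectors $\wh A^ja,\wh A^jb$ with $0\le j\le R$ lie in $Y_1+\langle z,\dots,\wh A^Rz\rangle$, which has dimension at most $2R$. Thus $p_1(\wh A)a=p_2(\wh A)b$ for polynomials of degree at most $R$, not both zero. The Krylov space of $b$ is large, so $p_1\ne0$. By \eqref{eq:kernel}, this leaves $2^{O(r)}$ possibilities for $\omega_1$. The same argument applies to $\omega_2$, and the component of $\omega$ in $V^\perp$ has at most $2^{2K}$ possibilities.

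\medskip
The family of all matrices \eqref{eq:X} with $\deg q\le2J$ has at most $2^{4n}$ members, and it is conjugated along with $A$. Since $n=o(rt)$, it remains to prove the following for a fixed $A$ and a fixed rich $X$: for a uniformly random orthogonal $O$ with columns $u_a$,
\begin{equation}\label{eq:goal}
\PP\big[\rank\Phi(O^TAO,O^TXO)\le2^{-20}r\big]\le2^{-\Omega(rt)}.
\end{equation}

\textbf{Step 2: Finding independent rows.}
Call $\cI\subseteq[t]$ \emph{free} if $\one$ and the vectors $u_a,Au_a,Xu_a$, for $a\in\bigcup_{i\in\cI}B_i$, are linearly independent. If there is no free set of size $r$, then some $\cI$ with $|\cI|<r$ is a maximal free set. Fix such a candidate $\cI$, condition on the corresponding $u_a$, and let $Y$ be the span of the listed vectors, so that $\dim Y\le12r$. Maximality means that for each $i\in[t]\setminus\cI$ there are combinations $C_a$ of $\Id,A,X$, not all trivial, with $\sum_{a\in B_i}C_au_a\in Y$.

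Choose $z_1,\dots,z_r\in Y^\perp$ such that the $3r$ vectors $z_l,Az_l,Xz_l$ are independent modulo $Y$. This can be done greedily, since each new vector must avoid seven subspaces of codimension at least $R-27r\ge3$ in $Y^\perp$. Then $\sum_{a\in B_i}(C_az_l)\cdot u_a=0$ for all $l\le r$ and $i\in[t]\setminus\cI$. By Lemma~\ref{lem:basis} and a union bound over $\cI$ and $(C_a)$, the probability that there is no free set of size $r$ is at most
\[(t+1)^r\,2^{12t}\,2^{18r^2}\,2^{-r(t-r)}\le2^{-rt/2}.\]

\textbf{Step 3: Exposing the columns.}
Fix $\cI$ of size $r$ and condition on values of the corresponding $u_a$ which make it free. Apply Lemma~\ref{lem:basis} to the $8r$ vectors $Au_a,Xu_a$. The joint law of the blocks $(O^TAO)[i,j]$ and $(O^TXO)[i,j]$, for $i\in\cI$ and $j\in[t]$, is then at most $2^{128r^2}$ times the uniform law. Under the uniform law, the entries $\Phi_{ij}$ are independent. Since $\Psi\ne0$, each takes any given value with probability at most $1-2^{-17}$. There are at most $2^{2^{-19}rt}$ matrices of size $r\times t$ and rank at most $2^{-20}r$. Hence the probability in \eqref{eq:goal} is at most
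\[2^{-rt/2}+t^r\,2^{128r^2}\,2^{2^{-19}rt}(1-2^{-17})^{rt}=2^{-\Omega(rt)}.\qedhere\]
\end{proof}

We also need one statement over $\Z$, which is proved in Appendix~\ref{app:generate}.

\begin{proposition}\label{prop:generate}
Fix $\Sigma\subseteq[n]$ with $t\le|\Sigma|\le n/2$. With probability $1-\exp(-\Omega(t))$, the vectors $A^je_a$ with $a\in\Sigma$ and $j\ge0$ generate the group $\Z^n$, and those with $j\le\lceil2n/|\Sigma|\rceil$ span $\Q^n$.
\end{proposition}

\section{Proof of Theorem~\ref{thm:large}}\label{sec:proof}

Let $\cR$ be the set of symmetric $\{0,1\}$-matrices $N$ for which the characteristic polynomial of $2N-\one\one^T$ has a factor of degree in $[d,n/2]$. Let $\cR'$ consist of those $N\in\cR$ which are regular and satisfy $f_N\notin(2,Q)^2$ for all $Q$ of degree at least $20K$. By Lemma~\ref{lem:regular} and Proposition~\ref{prop:shared},
\begin{equation}\label{eq:Rprime}
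\PP[A\in\cR\setminus\cR']=O(n^22^{-K}).
\end{equation}

For each $N\in\cR'$, fix a monic integer factor $\varphi_1$ of the characteristic polynomial, of degree $k\in[d,n/2]$. The \emph{label} of $N$ consists of $k$ and the $2J$ coefficients of $\varphi_1$ following the leading one. The roots of $\varphi_1$ lie in $[-n,n]$, so a label takes $O(J^2L)$ bits to record.

By Gauss's lemma, $f=f_N=gh$ with $g,h\in\Z[y]$ and $g$ proportional to $\varphi_1(2y)$. By Hensel's lemma, $g=g_\infty\prod_\pi g_\pi$ in $\Z_2[y]$, where $\pi$ ranges over the irreducible factors of $\bar f$, each $g_\pi$ is monic and reduces to a power of $\pi$, and $\bar g_\infty=1$. Factor $h$ in the same way, and set
\[S=\{\pi:\deg g_\pi>\deg h_\pi\},\qquad f_S=\prod_{\pi\in S}g_\pi h_\pi,\qquad g_0=g_\infty\prod_{\pi\notin S}g_\pi,\qquad h_0=\prod_{\pi\in S}h_\pi.\]
Then $\bar g_0\bar h_0\ne0$ and
\begin{equation}\label{eq:factor}
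gh_0=f_Sg_0,\qquad\deg g_0+\deg h_0\le\nu+\deg\gcd(\bar g,\bar h)\le22K.
\end{equation}
In particular $|\deg f_S-k|\le22K$, so $S$ is balanced. The \emph{color} of $N$ is the triple $(S,\,g_0\bmod4,\,h_0\bmod4)$. At most $2^{90K}$ colors occur among matrices with a given $\bar f$.

The following lemma is the only place where rationality of the factor is exploited. Primed symbols refer to $N'$.

\begin{lemma}\label{lem:equation}
Suppose $N,N'\in\cR'$ have the same color and label, and $f'\equiv f\pmod{2^j}$ for some $j\ge1$. Then for every $p\in\Z[y]$ of degree less than $J$,
\[\Res_S\big(p\,g_0'h_0\,(f'/f-1)\big)\equiv0\pmod{2^{2j}}.\]
\end{lemma}
\begin{proof}
Let $\rho_1=f_S'/f_S$ and $\rho_2=(f'/f_S')/(f/f_S)$. By uniqueness in Hensel's lemma, both are congruent to $1$ modulo $2^j\cO$. Hence
\[f'/f-1\equiv(\rho_1-1)+(\rho_2-1)\pmod{2^{2j}\cO}.\]
The function $\rho_2$ has no poles counted by $\Res_S$, so it suffices to show that $\Res_S(pg_0'h_0\rho_1)=0$. By \eqref{eq:factor}, $pg_0'h_0\rho_1=pg_0h_0'\cdot g'/g$. As the labels agree, $g'/g$ is a constant plus $O(y^{-2J-1})$ at infinity. Since $\deg(pg_0h_0')<2J$, the product is a polynomial plus $O(y^{-2})$, so its finite residues sum to zero. All of its finite poles are roots of $f_S$, and the claim follows.
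\end{proof}

For $\tau\in T$ and $\eps\in\F_2^n$ supported on $I$, let $A^{\tau,\eps}$ be obtained from $A$ by flipping the entries $(\tau,a)$ and $(a,\tau)$ for all $a$ with $\eps_a=1$.

\begin{definition}\label{def:crowded}
The matrix $A$ is \emph{crowded} if the conclusion of Proposition~\ref{prop:generate} holds for $\Sigma=I$ and $\Sigma=T$, and for every $\tau\in T$ there is an $\eps$ supported on $I$ such that $N_\tau=A^{\tau,\eps}$ satisfies the following:
\begin{itemize}
\item $(N_\tau,\eps)$ is regular and $N_\tau$ has property $(\dagger)$;
\item $\sigma_\eta N_\tau\in\cR'$ for at least a $2^{-K/4-1}$ fraction of $\eta\in\{0,1\}^{2t}$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:count}
There are at most $2^{o(n^2)}$ crowded matrices.
\end{lemma}

We first show that this lemma implies the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:large}]
Fix $\tau\in T$. Flips and switchings commute, so the maps $A\mapsto\sigma_\eta A^{\tau,\eps}$ form a group action. The probability that $A\in\cR'$ and that $\cR'$ has density less than $2^{-K/4}$ in the orbit of $A$ is therefore at most $2^{-K/4}$.

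For each $\eps$, the matrix $A^{\tau,\eps}$ is uniform. By Lemma~\ref{lem:regular} and Proposition~\ref{prop:rank}, the expected fraction of $\eps$ violating the first item of Definition~\ref{def:crowded} is $O(n^22^{-K})$. This fraction exceeds $2^{-K/4-1}$ with probability $O(n^22^{-3K/4})$.

If $A\in\cR'$ and neither of these events occurs, then by averaging some $\eps$ satisfies both items. We now take a union bound over $\tau$ and use \eqref{eq:Rprime}, Proposition~\ref{prop:generate}, and Lemma~\ref{lem:count}. This gives
\[\PP[A\in\cR]\le O(n^32^{-K/4})+\exp(-\Omega(t))+2^{o(n^2)-n^2/2}\le2^{-K/5}\le\exp(-dL^{-2.4}).\qedhere\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
We assign to each crowded $A$ a record of $o(n^2)$ bits which determines $A$ up to conjugation by a signed permutation matrix. This suffices, as there are $2^nn!$ such matrices. Set
\[m=\lceil2n/w\rceil,\qquad\ell=\lceil(2m+2)\log_2n\rceil+3=O(nL/w),\qquad u=n/L^2.\]

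\textbf{Step 1: Choosing the equations.}
For each crowded $A$ and each $\tau\in T$, fix $\eps$ and $N_\tau$ as in Definition~\ref{def:crowded}. All the matrices $\sigma_\eta N_\tau$ have the same $\bar f$. So there is a set $\Omega\subseteq\{0,1\}^{2t}$ of density at least $\theta=2^{-91K}$ on which $\sigma_\eta N_\tau$ lies in $\cR'$ and has a fixed color $(S,g_0\bmod4,h_0\bmod4)$.

For $p\in\F_2[y]$ of degree less than $J$, let $X_p(\omega)$ be the matrix \eqref{eq:X} formed from $N_\tau$, $\eps$, $S$, and $q=p\bar g_0\bar h_0$. A rectangle with sides $\alpha,\beta$ gives the linear functionals
\begin{equation}\label{eq:functional}
\omega\longmapsto\alpha^T\Phi(N_\tau,X_p(\omega))\beta
\end{equation}
on $\F_2^n$, which depend linearly on $p$. Let $U\subseteq\F_2^n$ be a subspace of dimension greater than $u$. Call a rectangle \emph{useful} for $(A,\tau,U)$ if its corners lie in $\Omega$ and \eqref{eq:functional} is nonzero on $U$ for every $p\neq0$.

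By two applications of the Cauchy--Schwarz inequality, a uniformly random rectangle has all corners in $\Omega$ with probability at least $\theta^4$. Its sides are independent and uniform. So for fixed $p\ne0$, the probability that \eqref{eq:functional} vanishes on $U$ equals
\[\mathbb{E}_{\omega\in U}\mathbb{E}_{\alpha,\beta}(-1)^{\alpha^T\Phi(N_\tau,X_p(\omega))\beta}=\mathbb{E}_{\omega\in U}2^{-\rank\Phi(N_\tau,X_p(\omega))}\le2^{-2^{-20}r}+2^{O(r)-u},\]
by $(\dagger)$. The sum of this bound over the fewer than $2^J$ choices of $p$ is less than $\theta^4/2$, by \eqref{eq:param}. Thus a random rectangle is useful with probability at least $\theta^4/2$. There are at most $2^{3n^2}$ triples $(A,\tau,U)$. Hence there is a single list of $\lceil6n^2\theta^{-4}\rceil$ rectangles containing a useful one for every triple. Fix such a list; a member of it is specified by $O(K)$ bits.

Starting from $U=\F_2^n$, repeatedly choose a useful rectangle from the list and replace $U$ by the common kernel in $U$ of its functionals. Each step lowers the dimension by $J$. After at most $n/J$ steps, we reach a subspace $U_\tau$ of dimension at most $u$.

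\textbf{Step 2: The record.}
The vectors $e_a$, $a\in I$, generate $\F_2^n$ under $A$. So there are integers $m_a\ge0$ such that the vectors $A^je_a$, with $a\in I$ and $0\le j<m_a$, form a basis modulo $2$. Let $W\in\mathrm{GL}_n(\Z_2)$ have these vectors as columns.

For $a\in B_i$, let $\kappa_a$ be the $a$th column of $\sigma_\eta A-A$, for any $\eta$ with $\eta_i=1$, with its entries in $B$ set to zero. Then
\begin{equation}\label{eq:neighbor}
\sigma_\eta N_\tau=A+\sum_i\eta_i\sum_{a\in B_i}(e_a\kappa_a^T+\kappa_ae_a^T)+C_\eta+e_\tau\eps^T+\eps e_\tau^T.
\end{equation}
Here $C_\eta$ is supported on $B\times B$ and is determined by $\eta$ and the restriction of $A$ to $B\times B$. We have also lifted $\eps$ to a $\{0,\pm1\}$-vector, with signs determined by the entries $A_{\tau a}$, $a\in I$. We call $\one$, the $e_a$ with $a\in B\cup I$, and the $\kappa_a$ with $a\in B$ the \emph{probe vectors}. The record of $A$ consists of the following data.
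\begin{enumerate}
\item[(a)] The restriction of $A$ to the index set $B\cup I\cup T$.
\item[(b)] The integers $m_a$ and, modulo $2^\ell$, the matrices $W^{-1}AW$ and $W^TW$ and the vectors $W^{-1}v$ for all probe vectors $v$.
\item[(c)] For each $\tau$: the vector $\eps$, the color, the rectangles chosen in Step 1, and the label of $\sigma_\eta N_\tau$ for every corner $\eta$ of these rectangles.
\item[(d)] For each $\tau$: the vector $W^{-1}e_\tau$ modulo $8$, a set $\Sigma_\tau$ of at most $u$ positions on which no nonzero vector of $\bar W^{-1}U_\tau$ vanishes identically, and the coordinates of $W^{-1}e_\tau$ in $\Sigma_\tau$ modulo $2^\ell$.
\end{enumerate}

Part (a) takes $O(w^2)$ bits. In (b), all but at most $t$ columns of $W^{-1}AW$ are coordinate vectors determined by $(m_a)$. Also, $W^TW$ is determined by $W^{-1}AW$ and the rows $e_a^TW$, $a\in I$, because $(A^je_a)^TW=e_a^TW(W^{-1}AW)^j$. So (b) takes $O(tn\ell)=O(n^2tL/w)$ bits. Part (c) takes $O(w(n/J)J^2L)=O(nwJL)$ bits, and (d) takes $O(wn+wu\ell)=O(wn+n^2/L)$ bits. By \eqref{eq:param}, the total is $o(n^2)$.

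\textbf{Step 3: Recovering the vectors $e_\tau$.}
Suppose that $A$ and $A'$ have the same record, and let $Y=W'W^{-1}$. By (b), modulo $2^\ell$ we have
\begin{equation}\label{eq:Y}
Y^TY\equiv\Id,\qquad Y^TA'Y\equiv A,\qquad Y^Tv'\equiv v\quad\text{for all probe vectors }v.
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
Y^{-1}e_\tau\equiv e_\tau\pmod{2^{\ell-2}}\qquad\text{for all }\tau\in T.
\end{equation}
Suppose this fails for some $\tau$. By (d), we can write $Y^{-1}e_\tau-e_\tau=2^j\omega$ with $3\le j\le\ell-3$ and $\bar\omega\neq0$. Since
\[2^jW^{-1}\omega=W'^{-1}e_\tau-W^{-1}e_\tau,\]
part (d) also shows that $\bar W^{-1}\bar\omega$ vanishes on $\Sigma_\tau$. We will show that $\bar\omega\in U_\tau$, which is a contradiction. Note that for $a\in B$, \eqref{eq:Y} gives $e_a\cdot Y^{-1}e_\tau\equiv e_a\cdot e_\tau=0\pmod{2^\ell}$. Thus the coordinates of $\omega$ in $B$ are divisible by $8$.

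Let $\eta$ be a corner of a rectangle recorded for $\tau$. Put $N=\sigma_\eta N_\tau$ and $N'=\sigma_\eta N_\tau'$. These matrices lie in $\cR'$ and have the same color and label. By (a), \eqref{eq:neighbor}, and \eqref{eq:Y}, after bordering $Y$ by $1$ and the vectors by $0$,
\[Y^T\cL_{N'}Y\equiv\cL_N-2^j(\omega\eps^T+\eps\omega^T)\pmod{2^\ell}.\]
Taking determinants and using $\min(2j,\ell)\ge j+3$ gives
\[f_{N'}/f_N\equiv1-2^{j+1}\omega^TG_N\eps\pmod{2^{j+3}\cO}.\]
Let $q_0\in\Z[y]$ be a fixed lift of the recorded polynomial $g_0h_0\bmod4$. Lemma~\ref{lem:equation}, applied with $j+1$ in place of $j$, shows that
\begin{equation}\label{eq:mod4}
\Res_S(pq_0\,\omega^TG_N\eps)\equiv0\pmod4\qquad\text{whenever }\deg p<J.
\end{equation}

Now apply \eqref{eq:switch} to $N_\tau$, and write $\cL=\cL_{N_\tau}$. We have $\cL_N^{-1}=\Gamma_\eta(\cL+2E_\eta)^{-1}\Gamma_\eta$, and $\Gamma_\eta$ fixes both $\eps$ and $\omega$ modulo $4$. Hence
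\[\omega^TG_N\eps\equiv\omega^T\cL^{-1}\eps-2\,\omega^T\cL^{-1}E_\eta\cL^{-1}\eps\pmod{4\cO}.\]
Sum \eqref{eq:mod4} over the four corners of the rectangle. The first term on the right does not depend on $\eta$, so it contributes $0$ modulo $4$. By Lemma~\ref{lem:carry}(2), the second contributes twice
\[\sum_{i,i'\le t}\alpha_i\beta_{i'}\big\langle\Psi(N_\tau[i,i']),X_{\bar p}(\bar\omega)[i,i']\big\rangle=\alpha^T\Phi(N_\tau,X_{\bar p}(\bar\omega))\beta.\]
So all the functionals \eqref{eq:functional} of all recorded rectangles vanish at $\bar\omega$. That is, $\bar\omega\in U_\tau$, and \eqref{eq:claim} follows.

\textbf{Step 4: Recovering the matrix.}
By \eqref{eq:Y} and \eqref{eq:claim}, we have $e_\tau^TA'^ie_{\tau'}\equiv e_\tau^TA^ie_{\tau'}\pmod{2^{\ell-2}}$ for all $\tau,\tau'\in T$ and $i\ge0$. Both sides are integers in $[0,n^i]$, so they are equal for $i\le2m+2$. Thus the families $(A^ie_\tau)$ and $(A'^ie_\tau)$, with $\tau\in T$ and $i\le m+1$, have the same Gram matrix. Some real orthogonal matrix $P$ therefore maps the first family to the second.

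The vectors with $i\le m$ span $\Q^n$, so $PA=A'P$. It follows that $P$ maps the group generated by all the $A^ie_\tau$ onto the group generated by all the $A'^ie_\tau$. Both groups are $\Z^n$. Hence $P$ is an integral orthogonal matrix, that is, a signed permutation matrix.
\end{proof}

\appendix

\section{Proof of Theorem~\ref{thm:main}}\label{app:main}

To exclude factors of small degree, we use the following estimate.

\begin{proposition}\label{prop:shift}
There are absolute constants $C,c>0$ such that, for every $\lambda\in\mathbb R$,
\[\PP[\det(M_n-\lambda\,\Id)=0]\le Ce^{-cn}.\]
\end{proposition}

For $\lambda=0$, this is contained in \cite[Theorem~1.1]{CJMS24}. Han \cite{Han25} shows that any real interval of radius $s/\sqrt n$ contains an eigenvalue with probability at most $Cs+Ce^{-cn}$, which gives the general case. It is also the case $\eps=0$ of \cite[Lemma~A.4]{SV26}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
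Let $d=\sqrt n/L^{0.6}$. If $\varphi$ is reducible, it has a monic integer factor of degree in $[1,n/2]$, with all roots in $[-n,n]$. The $j$th coefficient of such a factor is at most $n^{2j}$ in absolute value. So there are $\exp(O(d^2L))=e^{o(n)}$ candidates of degree less than $d$. By Proposition~\ref{prop:shift}, applied to one root of each candidate, one of them divides $\varphi$ with probability $e^{-\Omega(n)}$. By Theorem~\ref{thm:large}, a factor of degree in $[d,n/2]$ occurs with probability at most $\exp(-\sqrt n/L^3)$. Adding the two bounds proves the theorem.
\end{proof}

\begin{remark}
Proposition~\ref{prop:shift} matters only for the rate. Vershynin \cite[Theorem~1.1]{Ver14} bounds the same probability by $2\exp(-n^{c})$ for an absolute constant $c\in(0,1)$, uniformly in $\lambda$. Using this bound with $d=n^{c/3}$ gives unconditional irreducibility with probability $1-\exp(-n^{\Omega(1)})$.
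\end{remark}

\section{Proof of Proposition~\ref{prop:generate}}\label{app:generate}

For a prime ideal $\fp$ of $\Z[y]$, let $\Bbbk(\fp)$ be the fraction field of $\Z[y]/\fp$. We first bound the corank at all primes simultaneously.

\begin{lemma}\label{lem:corank}
Let $A_1$ be a uniformly random symmetric $\{0,1\}$-matrix of size at most $n$. With probability at least $1-2^{-n}$, the matrix $y-A_1$ has corank less than $3\sqrt n$ over $\Bbbk(\fp)$ for every $\fp$.
\end{lemma}
\begin{proof}
A symmetric matrix of rank $\rho$ over a field has an invertible principal $\rho\times\rho$ submatrix. Fix the index set $\Delta$ of such a submatrix, in at most $2^n$ ways, and suppose its complement $\Delta^c$ has size at least $3\sqrt n$. Condition on all entries outside $\Delta^c\times\Delta^c$. Let $P_0$ be the principal minor of $y-A_1$ on $\Delta$. For $a,b\in\Delta^c$, the minor on rows $\Delta\cup\{a\}$ and columns $\Delta\cup\{b\}$ is, up to sign, $P_{ab}-(A_1)_{ab}P_0$, where $P_{ab}\in\Z[y]$ is now fixed. If $\fp$ contains all these minors but not $P_0$, then $(A_1)_{ab}=0$ exactly when $P_{ab}\in\fp$.

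We claim that the pattern $\{(a,b):P_{ab}\in\fp\}$ takes only $n^{O(1)}$ values as $\fp$ varies. The nonzero $P_{ab}$ have $n^{O(1)}$ irreducible factors in $\Z[y]$ in total, counting rational primes. Each has degree at most $n$ and coefficients of size at most $\exp(n^{O(1)})$. The pattern is determined by which of these factors lie in $\fp$. Two nonassociate factors generate an ideal containing a nonzero integer of size $\exp(n^{O(1)})$, by taking a resultant, and they do not both vanish modulo any rational prime. So only $n^{O(1)}$ primes $\fp$ contain both. This proves the claim.

The block $\Delta^c\times\Delta^c$ has at least $9n/2$ independent entries. The total probability is therefore at most $2^nn^{O(1)}2^{-9n/2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:generate}]
Let $s=|\Sigma|$, let $A_1$ be the restriction of $A$ to $[n]\setminus\Sigma$, and let $b_1,\dots,b_s$ be the columns of $A$ indexed by $\Sigma$, restricted to $[n]\setminus\Sigma$. These columns are uniform and independent of each other and of $A_1$. Make $\Z^{n-s}$ a $\Z[y]$-module by letting $y$ act as $A_1$, and let $H_i$ be its quotient by the submodule generated by $b_1,\dots,b_i$. The first assertion follows once we show that $H_s=0$.

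Condition on an $A_1$ satisfying Lemma~\ref{lem:corank}. For each $\fp$, the dimension of $H_i\otimes\Bbbk(\fp)$ starts below $3\sqrt n$. While it is positive, it drops at each step with probability at least $1/2$, since a proper subspace contains at most half of all $\{0,1\}$-vectors. As $\sqrt n=o(s)$, it reaches zero within any given $\lfloor s/2\rfloor$ consecutive steps with conditional probability $1-e^{-\Omega(s)}$.

Apply this to the first $\lfloor s/2\rfloor$ steps and the at most $n$ primes generated by irreducible factors of $\det(y-A_1)$. With probability $1-e^{-\Omega(s)}$, the module $H=H_{\lfloor s/2\rfloor}$ is finite. Its order is then bounded by a minor of the matrix with columns $A_1^jb_i$, $j<n$, and so is $\exp(O(n^2L))$. Hence $H/\fp H\ne0$ for only $O(n^2L)$ maximal ideals $\fp$. Applying the same estimate to these ideals and the remaining steps gives $H_s=0$ with probability $1-e^{-\Omega(s)}$.

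For the second assertion, let $m=\lceil2n/s\rceil$ and work over $\F_2$. If the vectors $A^je_a$ with $j\le m$ do not span, there is an $\omega\neq0$ such that $\omega,A\omega,\dots,A^m\omega$ all vanish on $\Sigma$. Viewing $\omega$ as a vector on $[n]\setminus\Sigma$, we have $b_i\cdot A_1^j\omega=0$ for all $i\le s$ and $j<m$. If the vectors $A_1^j\omega$, $j<m$, are dependent, they span a nonzero invariant subspace orthogonal to all the $b_i$, contradicting $H_s=0$. If they are independent, these equations hold with probability $2^{-ms}\le2^{-2n}$, and a union bound over $\omega$ gives at most $2^{-n}$. Integer vectors which span modulo $2$ also span $\Q^n$, so the proof is complete.
\end{proof}

\end{document}
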